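\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\sE}{\mathsf E}
\newcommand{\sL}{\mathsf L}
\newcommand{\code}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Undecidability of Extremality for One-Row Minimal Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Basu, Hildebrand, and K\"oppe gave an algorithm that decides whether a piecewise linear minimal function with rational breakpoints is extreme for the one-row Gomory--Johnson model. The case of irrational breakpoints has remained open. We show that it admits no algorithm: extremality is undecidable for continuous three-slope functions with data in one fixed real number field, even within any given neighborhood of any continuous minimal function. The main step is a theorem in dynamics. The orbit problem, density of all orbits, and ergodicity are undecidable for interval exchange transformations with algebraic lengths.
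\end{abstract}

\section{Introduction}\label{sec:intro}

The infinite group relaxation of Gomory and Johnson~\cite{GJ} turns the search for general-purpose cutting planes into a question about real functions; see~\cite{survey} for a survey. For a single row of a simplex tableau, the relevant functions are the following.

\begin{definition}
Let $b\in\R\setminus\Z$. A function $\pi:\R\to\R$ is {\bf minimal} if
\begin{itemize}
\item[(C1)] $\pi$ is nonnegative and vanishes on $\Z$,
\item[(C2)] $\pi(x)+\pi(b-x)=1$ for every $x$, and
\item[(C3)] $\pi(x)+\pi(y)\geq\pi(x+y)$ for every $x$ and $y$.
\end{itemize}
It is {\bf extreme} if, in addition, it is not the average of two distinct minimal functions.
\end{definition}

A minimal function has period $1$ and gives the cut $\sum_i\pi(p_i)y_i\geq1$ for the nonnegative integer solutions of $\sum_ip_iy_i\in b+\Z$. The cut from an average of two functions is implied by their cuts. Recognizing the extreme functions has therefore been a central problem of the subject.

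The first answer was the two-slope theorem of~\cite{GJ}: a continuous piecewise linear minimal function with two slopes is extreme. For rational $b$, Basu, Hildebrand, and Molinaro~\cite{BHM} showed that such functions approximate every continuous minimal function, and Lebair and Basu~\cite{LB} proved the corresponding density theorem for any number of rows. Approximate information thus cannot rule out extremality, and one asks for an exact test.

Basu, Hildebrand, and K\"oppe~\cite{BHK} found such a test for piecewise linear functions with rational breakpoints. They also constructed a function that is extreme because certain of its breakpoints are irrational. Hong, K\"oppe, and Zhou~\cite{software} implemented a grid-free test with experimental support for algebraic breakpoints. Hildebrand, K\"oppe, and Zhou~\cite{HKZ} developed the underlying theory, in which the additivity relations of $\pi$ generate a system of partial translations and reflections. These works leave open whether some test terminates on all algebraic input. Minimality can be checked for such input by examining finitely many points.

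{\bf We prove that no extremality test exists for one-row functions with algebraic breakpoints, even for continuous functions with three slopes.} By the two-slope theorem, the number of slopes is optimal.

The difficulty is that translations and reflections preserve length. The usual simulation of a Turing machine by a piecewise affine map~\cite{KCG} moves along the tape by expanding and contracting, and neither operation is available here. We show that a bijective piecewise translation of an interval, that is, an interval exchange transformation, can nevertheless carry out an arbitrary computation. For these maps, Keane~\cite{Keane} proved that all orbits are dense if the permutation is irreducible and the lengths are rationally independent. Boshernitzan~\cite{Bosh} gave a test for this property when the lengths span a two-dimensional space over $\Q$. Dynnikov and Skripchenko~\cite{DS} studied general rational relations among the lengths, under which the property can hold on a fractal set of parameters. To our knowledge, no undecidability result was known for these problems.

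Section~\ref{sec:main} states the results and outlines the argument. Sections~\ref{sec:scheme} and~\ref{sec:automaton} encode the halting problem in a subtractive game on a graph. Section~\ref{sec:iet} converts the game into interval exchanges, and Section~\ref{sec:functions} converts interval exchanges into minimal functions. The proofs are concluded in Section~\ref{sec:proof}.

\section{Main Results and Overview of Proof}\label{sec:main}

An {\bf interval exchange} is a bijection $T$ of a half-open interval that is a translation on each of finitely many half-open subintervals. It is {\bf ergodic} if every measurable invariant set is Lebesgue null or conull. It {\bf splits} if some nonempty proper finite union of half-open intervals is invariant. An ergodic interval exchange does not split, and $T$ does not split if and only if all its orbits are dense~\cite{Keane}.

Both theorems below hold for one fixed field $\F\subseteq\R$, the real subfield of a cyclotomic field. Its elements are given exactly, by rational coordinates in a fixed basis.

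\begin{theorem}\label{thm:main}
Fix $b\in\Q\setminus\Z$, a continuous minimal function $\pi_0$, and $\epsilon>0$. There is an algorithm that, given a Turing machine, constructs a continuous piecewise linear minimal function $\pi$ such that
(i) $\pi$ has three slopes, and its breakpoints and its values at them lie in $\F$;
(ii) $\|\pi-\pi_0\|_\infty<\epsilon$; and
(iii) $\pi$ is extreme if and only if the machine does not halt.
\end{theorem}

Thus extremality is undecidable. Since the non-halting machines cannot be enumerated, there is not even a system of finite, mechanically checkable certificates that covers exactly the extreme functions in this class.

\begin{theorem}\label{thm:iet}
(i) There are an interval exchange $T$ with lengths in $\F$ and a point $z_*\in\F$ for which it is undecidable whether the forward orbit of a given $z\in\F$ contains $z_*$.

(ii) There is an algorithm that, given a Turing machine, constructs an interval exchange with lengths in $\F$ that splits if the machine halts and is ergodic otherwise. The permutation does not depend on the machine.
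\end{theorem}

The proofs use the following game. The vertices of a finite loopless multigraph carry real values $x_c$. To {\bf fire} $c$ is to subtract from $x_c$ the {\bf amount} $\sum_d\Omega_{cd}x_d$, where $\Omega_{cd}$ is the number of edges joining $c$ and $d$. A {\bf play} is an infinite sequence of firings during which all values stay nonnegative and tend to $0$. Firings are the inverses of the Dehn twist matrices in Penner's construction~\cite{Penner}; on a triangle they give the algorithm of Arnoux and Rauzy~\cite{AR}. There are four steps.

\begin{itemize}
\item[(i)] We construct a game with Laurent polynomial weights in which a fixed sequence of firings alternates with periodic stretches of growing length. Some of the amounts can be prescribed freely (Proposition~\ref{prop:scheme}). The way in which one long stretch reproduces another was suggested by the continued fraction patterns in~\cite{McM}.
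\item[(ii)] We substitute an integer matrix for the variable and obtain a play on a multigraph. The periodic stretches serve as the memory of an automaton. A run of the automaton selects some firings of one vertex, and the selected amounts telescope to a number $z\in\F$ that can be computed from the input alone (Proposition~\ref{prop:select}).
\item[(iii)] A play is a sequence of first return maps of an interval exchange, and $z$ is a point whose orbit follows the selected firings. A double cover in the spirit of Veech~\cite{Veech} turns halting into splitting (Proposition~\ref{prop:iet}).
\item[(iv)] We build a minimal function whose perturbations correspond to invariant functions of the interval exchange (Proposition~\ref{prop:function}). This step uses the reflection relations of~\cite{BHK}, and the device from~\cite{BHM,LB} of creating slack in (C3) before a steep fill-in.
\end{itemize}

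\paragraph{Notation and terminology.}
Let $u$ be an indeterminate and let
\[
R:=\{p\in\Q[u,u^{-1}] \mid p(1)\in\Z\}.
\]
For a Laurent polynomial $p$, the highest and lowest exponents are $\deg p$ and $\ord p$, and the corresponding terms are its {\bf leading} and {\bf trailing} terms. Degrees and leading terms in $\Q(u)$ are defined by expansion in descending powers of $u$. We write $p\sim q$ if the leading terms agree. We call $p$ {\bf positive} if its leading coefficient is positive. An element of $R$ is {\bf large} if its leading and trailing coefficients are positive and $\ord p<0<\deg p$.

\section{A Game with Growing Delays}\label{sec:scheme}

This section leads to Proposition~\ref{prop:scheme}. We first allow external inputs, which make the construction flexible, and then remove them. Throughout, fix an even $G\geq2$ and set
\[
m:=25(G+1),\qquad \Lambda:=u^m,\qquad \gamma:=u^{-2m},\qquad \mu:=u-u^{-1},\qquad p_j:=u^{-50j}.
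\]
Also fix $\omega_1,\dots,\omega_G\in\Q[u,u^{-1}]$, all of whose exponents lie in $[-6m+2,-1]$.

Consider finitely many vertices with symmetric {\bf weights} $\Omega_{cd}\in R$, where $\Omega_{cc}=0$, and {\bf multiplicities} $n_c\in R$. The amount of a firing of $c$ is now $\sum_d\Omega_{cd}n_dx_d$. Two vertices are {\bf linked} if their weight is positive and has positive degree.

Some vertices are grouped into {\bf modules}; the others are {\bf fuses}. A module is a pair $(a,a')$ of vertices of multiplicity $1$ with $\Omega_{aa'}=\rho-\rho^{-1}$, where $\rho\in\{u,\Lambda\}$. Weights between different modules are zero. The {\bf load} on a module vertex $c$ is $g_c:=\sum_{f\text{ fuse}}\Omega_{cf}n_fx_f$, and the {\bf effective vector} of the module is
\[
(y_a,y_{a'}):=\big(x_a+g_{a'}/\Omega_{aa'},\ x_{a'}+g_a/\Omega_{aa'}\big).
\]
Firing $a$ has amount $\Omega_{aa'}y_{a'}$ and lowers $y_a$ by this amount, and similarly for $a'$. A {\bf round} consists of firing $a$ and then $a'$. If $y$ is a multiple of $(\rho,1)$, a round multiplies it by $\rho^{-2}$.

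\begin{definition}\label{def:scheme}
A {\bf scheme} consists of such data, a finite sequence $\Wcal$ of firings, and initial values in $R+R\delta$, where $\delta$ is a second indeterminate, subject to the following conditions.
\begin{itemize}
\item[(S1)] Every multiplicity is $1$ or large. Two vertices with nonzero weight are either linked, or have weight $1$ and multiplicities $1$.
\item[(S2)] Every fuse $f$ has a positive initial value $\varphi_f\in R$, and has value $\varphi_f\delta$ after $\Wcal$.
\item[(S3)] For every module there are $Z,Z'\in R$, with $Z$ positive, and an integer $k\geq1$, such that $\Wcal$ changes its effective vector from $(Z-Z'\delta)(\rho,1)$ to $\gamma^k(Z-Z'\gamma\delta)(\rho,1)$.
\end{itemize}
An {\bf open scheme} is defined in the same way, except that every fuse $f$ has an {\bf input} $\sigma_f(\delta)\in R+R\delta$, with $\sigma_f(0)$ positive, that is added to the amount of each firing of $f$.
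\end{definition}

The purpose of (S2) and (S3) is the following. If $\delta$ is a high power of $\gamma$, then $\Wcal$ followed by suitably many rounds reproduces the initial state, scaled by $\delta$ and with $\gamma\delta$ in place of $\delta$.

We say that a scheme, open or not, {\bf has gates} $\omega_1,\dots,\omega_G$ if two further conditions hold. First, it has a {\bf main module} $(a,a')$ with $\rho=u$, $k=1$, $Z=D$, and $Z'=D\gamma$, for some positive $D\in R$. Second, $\Wcal$ contains disjoint groups of firings of $a$, the {\bf gates} $j=1,\dots,G$, with amounts
\begin{equation}\label{eq:gate}
D\mu\big(\alpha(1-\delta)+\omega_j\delta\big),\qquad
\alpha=\begin{cases}2p_j,\ p_j/2,\ p_j/2&\text{for odd $j$ (three firings)},\\ p_j,\ p_j&\text{for even $j$ (two firings)}.\end{cases}
\end{equation}

\subsection{Prescribing the Amounts}

\begin{lemma}\label{lem:open}
There is an open scheme with gates $\omega_1,\dots,\omega_G$.
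\end{lemma}

\begin{proof}
There is one module $(a,a')$. Define the {\em steps}
\[
\Wcal_0:=aa,\qquad
\Wcal_j:=\begin{cases}a\,e_j'\,aa\,e_j&j\text{ odd},\\ aa\,e_j&j\text{ even}\end{cases}\quad(1\leq j\leq G),\qquad
\Wcal_{G+1}:=a'a',
\]
and let $\Wcal_{G+2}$ be empty. The fuses $e_j$, $e_j'$, and $o$ are joined only to $a$, and the fuse $o'$ only to $a'$, all with weight $1$. For $-1\leq\tau\leq G+2$ there is a {\em layer} of two fuses $f_\tau^s$, $s=\pm1$. Write $\ell_\tau$ for firing both, and put
\[
\Wcal:=o\,o'\,\ell_{-1}\,(\ell_0\ell_{-1}\Wcal_0)(\ell_1\ell_0\Wcal_1)\cdots(\ell_{G+2}\ell_{G+1}\Wcal_{G+2})\,\ell_{G+2}.
\]
Layer $\tau$ fires twice. Between its two firings lie the second firing of layer $\tau-1$, the step $\Wcal_\tau$, and the first firing of layer $\tau+1$, whenever these exist.

{\bf Weights.} Let $r_\tau$ be the number of module firings in $\Wcal_\tau$, and let $c_\tau\in\{a,a'\}$ be the vertex that fires. Put $Y:=1-\gamma$, $Y':=\gamma-\gamma^3$, and
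\[
h_j:=D\mu\omega_j\ \ (1\leq j\leq G),\qquad
h_0:=\frac12\Big(Du(Y-Y')-\sum_{j=1}^Gr_jh_j\Big),\qquad
h_{G+1}:=\frac D2(Y-Y').
\]
These will be the amounts at $\delta=1$. Set $\kappa_\tau:=h_\tau-D\mu Y$ for $0\leq\tau\leq G$, set $\kappa_{G+1}:=h_{G+1}-D\mu uY'$, and set $h_{G+2}=\kappa_{G+2}=0$. Define
\[
n:=-(G+3)-\frac14\sum_{\tau}r_\tau h_\tau\kappa_\tau,\qquad
J_\tau:=n+\sum_{i=0}^{\tau}\Big(1+\frac14r_ih_i\kappa_i\Big),
\]
so that $J_{-1}=n$ and $J_{G+2}=0$. We have
\[
-\sum_\tau r_\tau h_\tau\kappa_\tau=D^2(u^2-1)(Y^2-Y'^2)-\sum_\tau r_\tau h_\tau^2 .
\]
We take $D$ to be a positive integer. By the bounds on the exponents of the $\omega_j$, this expression has leading term $D^2u^2/2$ and trailing term $D^2\gamma^6/2$. Give the fuses of layer $-1$ multiplicity $n$, and all other vertices multiplicity $1$. For $0\leq\tau\leq G+1$, the remaining nonzero weights are
\begin{gather*}
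\Omega(f_\tau^s,c_\tau):=u^2+\tfrac12s\kappa_\tau,\qquad
\Omega(f_{-1}^s,f_0^{s'}):=u^4+ss',\\
\Omega(f_\tau^s,f_{\tau+1}^{s'}):=u^4+\tfrac12s'u^2r_\tau h_\tau+ss'J_\tau .
\end{gather*}
Choose $D$ even and divisible enough that all these quantities have integer coefficients. Then $n$ is large. Since $h_\tau$ and $\kappa_\tau$ have degree at most $1$, condition (S1) holds, and every product $\Omega_{cd}n_d$ has degree at most $6$.

It suffices to specify the inputs and values at $\delta=0$ and $\delta=1$, and to interpolate affinely.

{\bf The run at $\delta=0$.} Give every layer fuse input $\gamma$. Start from the required final state, in which the fuses are $0$ and $(x_a,x_{a'})=D\gamma(u,1)$, and undo the firings one at a time. The largest degree of a value is at first $1-50(G+1)$. Undoing one symbol $a$, $a'$, or $\ell_\tau$ raises it by at most $6$. There are at most seven such symbols after the last gate, between consecutive gates, or before the first gate.

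Inductively, when we arrive at the end of $\Wcal_j$, where $1\leq j\leq G$, all values have degree at most $-50j-7$. Hence $x_a$, and the amount $h$ that a firing of $a$ would have at this moment, have smaller degree than $\mu p_j$. Give $e_j$ the positive input $D\mu\alpha-h-x_a$, where $\alpha=p_j/2$ for odd $j$ and $\alpha=p_j$ for even $j$. Before it fires, $e_j$ then has value $D\mu\alpha-h$, so the two preceding firings of $a$ have amount $D\mu\alpha$. For odd $j$, undoing them leaves $h=D\mu p_j/2$ and $x_a\sim D\mu p_j$. The positive input $2D\mu p_j-h-x_a$ for $e_j'$ gives the remaining amount. After undoing $\Wcal_j$ the largest degree is $1-50j$, so the induction continues.

When only $o$ and $o'$ remain to be undone, the values and loads of $a$ and $a'$ have negative degree. Choose the last two inputs so that
\[
\varphi_o=\mu(D-x_{a'})-g_a,\qquad \varphi_{o'}=\mu(Du-x_a)-g_{a'} .
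\]
These inputs, $\varphi_o-x_a$ and $\varphi_{o'}-x_{a'}$, are positive, and the initial effective vector becomes $D(u,1)$. This run defines all the $\varphi_f$, and they are positive elements of $R$.

{\bf The run at $\delta=1$.} Start with the same fuse values, and lower $(x_a,x_{a'})$ by $D\gamma(u,1)$, so that the effective vector is $DY(u,1)$. We claim that the inputs can be chosen to give the following amounts: $h_\tau$ for each module firing in $\Wcal_\tau$; first $-s$ and then $s$ for $f_\tau^s$; and $0$ for every other fuse. We check that the values determined by these amounts obey the firing rule.

During $\Wcal_\tau$, the only fuses away from their initial values are the $f_\tau^s$, which exceed them by $s$. They raise the load on $c_\tau$ by $\kappa_\tau$. So the firing rule gives the amount $D\mu Y+\kappa_\tau=h_\tau$ for $\tau\leq G$. These firings lower $x_a$ by $Du(Y-Y')$ in total. Therefore the rule gives $D\mu uY'+\kappa_{G+1}=h_{G+1}$ for $a'$.

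For each fuse, choose the input that makes its first amount correct. For $\tau\geq0$, the second amount of $f_\tau^s$ exceeds the first by
\[
-\big(u^2+\tfrac12s\kappa_\tau\big)r_\tau h_\tau+\big(u^2r_\tau h_\tau+2sJ_\tau\big)-2sJ_{\tau-1}=2s .
\]
The three terms come from $c_\tau$, layer $\tau+1$, and layer $\tau-1$. The formula holds at $\tau=0$ because $J_{-1}=n$, and at $\tau=G+2$ because $J_{G+2}=0$. For $\tau=-1$ the difference is $\sum_{s'}(u^4+ss')s'=2s$ as well. This proves the claim.

The fuses return to their initial values, and the final effective vector is $DY'(u,1)$. Together, the two runs give (S2), (S3), and~\eqref{eq:gate}.
\end{proof}

\subsection{Removing the Inputs}

The next lemma allows us to treat integrality and positivity separately.

\begin{lemma}\label{lem:approx}
Suppose that a finite linear system over $R$ has a solution $w^0$ over $R$, and a solution $w$ over $\Q(u)$ with no zero entry. Then it has a solution over $R$ whose entries have the same leading terms as those of $w$.
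\end{lemma}

\begin{proof}
Write $w-w^0=w^1/p$, with $p$ and the entries of $w^1$ in $R$. Truncate the expansion of $1/p$ at degree $-k$, and add a rational multiple of $u^{-k}$ so that the result $q$ vanishes at $1$. Then $q\in R$ and $\deg(q-1/p)\leq-k$. For large $k$, the solution $w^0+qw^1$ is as required.
\end{proof}

\begin{lemma}\label{lem:close}
After all values and inputs of an open scheme are multiplied by a suitable positive monomial, it can be extended to a scheme in which the old firings have the same amounts.
\end{lemma}

\begin{proof}
For a fuse $f$, write $\psi_f:=n_f\varphi_f$ and $\sigma_f=\sigma_f^0+\sigma_f^1\delta$. Put
\[
\Gamma:=\sum_{f\text{ old}}\psi_f\,\sigma_f(-1),\qquad K:=\Lambda^3\sum_{f\text{ old}}\psi_f .
\]
We may assume that $\Gamma$ is positive, by including among the old fuses an isolated fuse that fires once, with value $u^k$ and input $u^k(1-\delta)$ for a large $k$. After scaling by $6u^{-k'}$, we may also assume that $\Gamma/6\in R$, that $\deg\psi_f\leq-3m$, and that $\sigma_f^0$ and $\sigma_f^1$ have degree at most $0$.

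{\bf Three new modules.} Write $[k]:=1+\gamma+\dots+\gamma^{k-1}$, and let $N$ be a sufficiently large integer. For $i=1,2,3$ and $k=N+i-1$, put
\[
A_i:=\gamma^k[k+1],\quad B_i:=[k],\quad \xi_i:=A_i-B_i\delta,\quad O_i:=(1-\gamma^k)[k+1],\quad P_i:=(\Lambda^2-1)O_i .
\]
Add modules $(a_i,a_i')$ with $\rho=\Lambda$ and values $(\Lambda\xi_i,\xi_i)$. They do not fire in $\Wcal$. We will arrange that their initial loads satisfy
\begin{equation}\label{eq:load}
\Lambda g_{a_i}=g_{a_i'}=P_i\qquad(i=1,2,3).
\end{equation}
Their initial and final effective vectors are then $(\xi_i+O_i)(\Lambda,1)$ and $(\xi_i+O_i\delta)(\Lambda,1)$. This gives (S3), because
\[
\xi_i+O_i=[k+1]-[k]\delta,\qquad \xi_i+O_i\delta=\gamma^k\big([k+1]-[k]\gamma\delta\big).
\]

The elements $\xi_1,\xi_2,\xi_3$ generate $R+R\delta$ as an $R$-module. Indeed, consecutive differences divided by $\gamma^k$ give $\eta_k:=\gamma^{k+1}(1+\gamma)-1-\delta$ for $k=N,N+1$, and $\eta_N-\eta_{N+1}$ is a unit times $1-\gamma^2$. Moreover, $\xi_1-[N]\eta_N$ is a polynomial in $\Z[\gamma]$ that equals $1$ at $\gamma=\pm1$, and so is congruent to $1$ modulo $1-\gamma^2$. Thus the span contains $1$, and then also $\delta$.

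{\bf Four new fuses.} Define
\[
S_\sE:=\sum_iP_iB_i-\frac\Gamma2-\Big(\frac\Gamma6-K\Big)A_1,\qquad
S_\sL:=\sum_iP_iA_i+\Big(\frac\Gamma6-K\Big)A_1 .
\]
For large $N$, their leading terms are $3\Lambda^2$ and $\Lambda^2\gamma^N$, and their trailing terms are $\gamma^{3N+5}$ and $\gamma^{4N+8}$. Add {\em early} fuses $\sE,\sE'$ with value $u$ and multiplicities $1$ and $S_\sE u^{-2}-1$. Add {\em late} fuses $\sL,\sL'$ with value $\Lambda^{-N}$ and multiplicities $1$ and $S_\sL\Lambda^{2N}-1$. The multiplicities of $\sE'$ and $\sL'$ are large. The new firing sequence is $\sE\,\sE'\,\Wcal\,\sL'\,\sL$.

The unknowns are the weights on the following new edges:
\begin{itemize}
\item from each old fuse to $a_1$ and to the four new fuses;
\item from each early fuse to every $a_i'$ and to both late fuses;
\item from each late fuse to every $a_i$ and $a_i'$.
\end{itemize}
For the new fuses, set $\sigma_f:=\varphi_f(1-\delta)$. Let $C_f$ be the contribution of the new edges to the amount of $f$, computed on the assumption that finished fuses have value $\varphi_f\delta$. For an old fuse it is the same at every firing. We need~\eqref{eq:load} and
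\begin{equation}\label{eq:supply}
C_f=\sigma_f\qquad\text{for every fuse }f .
\end{equation}
This is a linear system over $R$. A solution over $R$ in which all unknowns are positive and of positive degree proves the lemma.

Let $H$ be the sum of $\Omega_{ff'}\psi_f\psi_{f'}$ over the new edges between fuses. On such an edge, one end sees the initial value of the other, and the other sees the final value of the first. Hence~\eqref{eq:load} implies $\sum_f\psi_fC_f=H(1+\delta)+2\sum_iP_i\xi_i$. Also,
\[
\sum_f\psi_f\sigma_f(-1)=\Gamma+2S_\sE+2S_\sL=2\sum_iP_i(A_i+B_i).
\]
Therefore~\eqref{eq:load} implies
\begin{equation}\label{eq:balance}
\sum_f\psi_f(C_f-\sigma_f)=(H-H_0)(1+\delta),
\end{equation}
where $H_0\in R$ does not depend on the unknowns.

{\bf A solution over $R$.} The elements $\psi_\sE$ and $\psi_\sL$ are units. Satisfy~\eqref{eq:supply} for each old fuse using only its weights to $\sE$ and $\sL$. Choose $\Omega_{\sE\sL}$ so that $H=H_0$, with the other weights between new fuses zero. Satisfy~\eqref{eq:supply} for $\sE,\sE',\sL'$ using their weights to the $a_i'$; this is possible because the $\xi_i$ generate. Give $\sL'$ weight zero to the $a_i$, and use the weights from $\sL$ to the new modules to satisfy~\eqref{eq:load}. The equation for $\sL$ now follows from~\eqref{eq:balance}.

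{\bf A positive solution over $\Q(u)$.} Give $\sE'$ the same weights as $\sE$, and $\sL'$ the same weights as $\sL$. Put
\[
\Psi_\sE:=\psi_\sE+\psi_{\sE'}\sim3u^{2m-1},\qquad \Psi_\sL:=\psi_\sL+\psi_{\sL'}\sim\Lambda^{2-N}.
\]
Let $Q_2:=\Gamma/6$, and determine $Q_1,Q_3$ from
\begin{equation}\label{eq:Q}
\sum_iQ_iA_i=\frac\Gamma6A_1,\qquad \sum_iQ_iB_i=\frac\Gamma2+\Big(\frac\Gamma6-K\Big)A_1 .
\end{equation}
Since $A_i/A_1\sim\gamma^{i-1}$ and $B_i\sim1$, we get $Q_i\sim\Gamma/6$ for all $i$ when $N$ is large. With $f$ ranging over the old fuses, define
\begin{align*}
\Omega_{fa_1}&:=\Lambda^2,&
\Omega_{f\sE}&:=\frac{\sigma_f^1+\Lambda^3B_1}{\Psi_\sE},&
\Omega_{f\sL}&:=\frac{\sigma_f^0-\Lambda^3A_1}{\Psi_\sL},\\
\Omega_{\sE a_i'}&:=\frac{P_i-Q_i}{\Psi_\sE},&
\Omega_{\sL a_i'}&:=\frac{Q_i}{\Psi_\sL},&
\Omega_{\sL a_i}&:=\frac{P_i-K\mathbf 1_{i=1}}{\Lambda\Psi_\sL},
\end{align*}
and define $\Omega_{\sE\sL}$ by
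\[
\Omega_{\sE\sL}\Psi_\sE\Psi_\sL:=S_\sE-\sum_i(P_i-Q_i)A_i-\sum_{f\text{ old}}\psi_f(\sigma_f^1+\Lambda^3B_1)\sim3\Lambda^2 .
\]
Then~\eqref{eq:load} holds, as does~\eqref{eq:supply} for the old fuses. For the early fuses, the constant term of~\eqref{eq:supply} is the last display, and the coefficient of $\delta$ is the second equation in~\eqref{eq:Q}. For the late fuses, \eqref{eq:supply} holds at $\delta=0$ by the first equation in~\eqref{eq:Q}, and at $\delta=-1$ by~\eqref{eq:balance}.

All these weights are positive. The degrees of $\Omega_{f\sE}$ and $\Omega_{\sE a_i'}$ are $m+1$ and $1$, and the degrees of the weights at $\sL$ tend to infinity with $N$. Lemma~\ref{lem:approx} now gives the required solution.
\end{proof}

Combining the two constructions gives the following result. Items (i)--(iii) can be read off from them and will be used in Section~\ref{sec:iet}.

\begin{proposition}\label{prop:scheme}
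There is a scheme with gates $\omega_1,\dots,\omega_G$ in which
\begin{itemize}
\item[(i)] every fuse fires in $\Wcal$ and is linked to $a_1$ or $a_1'$;
\item[(ii)] the fuse $\sL$ fires last and is linked to both vertices of every module except the main one;
\item[(iii)] both $a$ and $a'$ have firings in $\Wcal$ outside the gates, each firing of either vertex lies between the two firings of a layer fuse linked to it, and every layer fuse is linked to $a_1$ and to $\sL$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:close} to the open scheme of Lemma~\ref{lem:open}, absorbing the scaling factor into $D$.
\end{proof}

\section{Simulating an Automaton}\label{sec:automaton}

We now turn the scheme into a play on a multigraph and encode computations in it. The outcome is Proposition~\ref{prop:select}.

\subsection{From Schemes to Graphs}

We use a theorem of Hsia, Kitaoka, and Kneser~\cite{HKK}. For a positive definite integer matrix $S$ of order $k\geq2\nu+3$ there is a constant $C$ with the following property. If a positive definite integer matrix $B$ of order $\nu$ has minimum greater than $C$ on nonzero integer vectors, and $X^TSX=B$ is solvable over every $\Z_p$, then it is solvable over $\Z$.

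Take $\nu\geq2$, $k:=2\nu(\nu+1)$, and $S=I$. The form $x^TBx$ is an integer combination of the $k/4$ squares $x_i^2$ and $(x_i+x_j)^2$, and every integer is a sum of four squares in $\Z_p$. So the local condition always holds, and
\begin{equation}\label{eq:HKK}
B=\sum_{i=1}^kr_ir_i^T\ \text{ with } r_i\in\Z^\nu,\quad\text{whenever all eigenvalues of $B$ exceed $C$.}
\end{equation}

\begin{lemma}\label{lem:graph}
For every scheme there is a real cyclotomic field $\F$, and there are arbitrarily large $\lambda\in\F$, with the following property. Some multigraph, with a block of vertices $V_c$ for each vertex $c$ of the scheme, carries positive numbers $v_i\in\F$ such that
\begin{equation}\label{eq:blocks}
\sum_{j\in V_d}\#\{\text{edges joining $i$ and $j$}\}\,v_j=\Omega_{cd}(\lambda)\,n_d(\lambda)\,v_i\qquad(i\in V_c).
\end{equation}
If $c$ and $d$ are linked, then any $i\in V_c$ and $j\in V_d$ are joined by at least two edges.
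\end{lemma}

\begin{proof}
Let $U:=(\min(i,j))_{i,j\leq\nu}$, with $\nu$ divisible by $3$. This symmetric matrix has determinant $1$. Its inverse is tridiagonal, with eigenvalues $2+\zeta^j+\zeta^{-j}$ for $1\leq j\leq\nu$, where $\zeta$ is a primitive $(2\nu+1)$-th root of unity. So the eigenvalues of $U$ lie in $\F:=\Q(\zeta+\zeta^{-1})$, exceed $1/4$, and differ from $1$. The largest one, $\lambda_1$, is simple and has a positive eigenvector $v\in\F^\nu$. Put $\hat v:=v/|v|$. The trace shows that $\lambda_1\geq(\nu+1)/2$. Choose $\nu$ so large that $\lambda_1>4^{-\ord p}$ for every nonzero weight and multiplicity $p$.

Let $V:=U^M$ and $\lambda:=\lambda_1^M$, where $M\to\infty$ through exponents for which $V\equiv I$ modulo a fixed, sufficiently divisible integer. For each weight or multiplicity $p$, the matrix $p(V)$ is then integral and congruent to $p(1)I$ modulo $2^k$, because $u-1$ divides $p-p(1)$. If $\deg p>0$, the choice of $\nu$ gives
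\begin{equation}\label{eq:rankone}
p(V)=p(\lambda)\big(\hat v\hat v^T+o(1)\big).
\end{equation}

We claim that $n_c(V)=X_c^TX_c$ for an integer matrix $X_c$ whose rows $r$ are nonzero and satisfy $\langle r,\hat v\rangle\geq\varepsilon|r|$, with $\varepsilon>0$ independent of $M$. If $n_c=1$, take $X_c=I$. Otherwise write $n_c(V)=2^kB+jI$, with $B$ integral and $0\leq j<2^k$. Since $n_c$ is large, all eigenvalues of $B$ tend to $+\infty$. Let $\beta$ be the eigenvalue on $\hat v$, let $\eta:=1/(16k)$, and let $r_0$ be an integer vector nearest to $\sqrt{(1-\eta)\beta}\,\hat v$. Then
\[
r_0r_0^T\preceq(1-\eta^2)\beta\,\hat v\hat v^T+(1+\eta^{-1})\nu I .
\]
So all eigenvalues of $B-r_0r_0^T$ tend to $+\infty$, while its trace is $(\eta+o(1))\beta$. By~\eqref{eq:HKK} it equals $\sum_{i=1}^kr_ir_i^T$, and $\sum_{i=1}^k|r_i|\leq(\frac14+o(1))\sqrt\beta$ by Cauchy--Schwarz. The $2^k$ vectors $r=r_0\pm r_1\pm\dots\pm r_k$ therefore satisfy $\langle r,\hat v\rangle\geq|r|/3>0$, and $\sum rr^T=2^kB$. Adding $j$ copies of the rows of $I$ proves the claim.

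Index $V_c$ by the rows of $X_c$, let the numbers on $V_c$ be the entries of $X_cv$, and take $X_c\,\Omega_{cd}(V)X_d^T$ as the adjacency matrix between $V_c$ and $V_d$. For linked vertices its entries tend to $+\infty$, by~\eqref{eq:rankone} and the claim. In the other cases it is $0$ or $I$, by (S1). Applying it to $X_dv$ gives~\eqref{eq:blocks}.
\end{proof}

\paragraph{The play.}
Apply Lemma~\ref{lem:graph} to the scheme of Proposition~\ref{prop:scheme}, and call the multigraph $\Gcal$. From now on $u=\lambda>1$, with $\lambda$ so large that all $\varphi_f$ and $Z$ are positive real numbers. Give $i\in V_c$ the value $v_ix_c$. By~\eqref{eq:blocks}, firing all vertices of $V_c$ in $\Gcal$ has the same effect as firing $c$ in the scheme.

Let $x(\delta)$ be the initial state of the scheme. Fix a large integer $t_*$, and put $s_{t_*}:=1$ and $s_{t+1}:=\gamma^ts_t$. For $t\geq t_*$, {\bf cycle} $t$ starts from $s_tx(\gamma^t)$ and performs $\Wcal$. It continues with a {\bf wait}, in which each module performs $t-k$ rounds if $\rho=\Lambda$, and $m(t-k)$ rounds if $\rho=u$; here $k$ is the exponent in (S3). By (S2) and (S3), the cycle ends at $s_{t+1}x(\gamma^{t+1})$. Rounds of different modules commute. We order each wait so that it begins with one round of every module and ends with two rounds of every module.

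For large $t_*$, all values are positive just after each occurrence of $\Wcal$, since the normalized module values tend to $\gamma^kZ(\rho,1)$. Undoing a firing preserves positivity, so all values are positive at all times. As $s_t\to0$, the cycles form a play.

In cycle $t$, the amounts of $a$ divided by $D\mu$ include
\begin{align}
&s_t\alpha-s_{t+1}(\alpha-\omega_j)&&\text{in gate $j$, with $\alpha$ as in~\eqref{eq:gate}},\label{eq:amount1}\\
&s_tp-s_{t+1}\gamma^2p&&\text{in the wait, for each even power $p$ of $u$ with $\gamma^t<p\leq\gamma$}.\label{eq:amount2}
\end{align}
We will select firings so that the terms in $s_{t+1}$ from one cycle cancel against those from the next. Then~\eqref{eq:amount2} copies a stored symbol into the next cycle, and~\eqref{eq:amount1} rewrites it.

\subsection{Selecting Firings}

Fix a universal deterministic queue automaton. In each step it removes the first symbol of its queue, changes state, and appends at most two symbols. From a Turing machine one can compute an initial queue on which the automaton reaches its halting state if and only if the machine halts. (The standard construction cycles the configuration of a universal machine through the queue.)

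Add a padding symbol, so that every step appends exactly two symbols. On reading the padding symbol, the automaton keeps its state and appends two padding symbols. Denote the halting state by $0$, and add a void symbol, also denoted by $0$. Extend the transition function by $\Phi(q,w):=(0,0,0)$ if $q=0$ or $w=0$. Pad the initial queue to a word $w_{t_0}\cdots w_{2t_0}$ with $t_0\geq t_*$, and let $q_{t_0}\neq0$ be the initial state. The run is
\[
(q_{t+1},w_{2t+1},w_{2t+2})=\Phi(q_t,w_t)\qquad(t\geq t_0).
\]
If the machine halts, then $q_t=0$ and $w_t=0$ for all large $t$. Otherwise neither is ever $0$.

Assign to each pair $(q,w)$ with $q,w\neq0$ its own two gates $j$ and $j+1$, with $j$ odd. This determines $G$. Put
\[
\theta_{qw}:=p_j+p_{j+1},\qquad \code q:=\sum_{w\neq0}\theta_{qw},\qquad \code w:=\sum_{q\neq0}\theta_{qw},\qquad\code0:=0 .
\]
If $\Phi(q,w)=(q',w',w'')$, define the Laurent polynomials
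\[
\chi_{qw}:=\code{q'}+\gamma\code{w''}+\gamma^2\code{w'},\qquad \omega_j:=\tfrac13\chi_{qw},\qquad \omega_{j+1}:=\theta_{qw}-\tfrac23\chi_{qw}.
\]
Their exponents lie in $[-6m+50,-50]$, as Section~\ref{sec:scheme} requires. This choice fixes $\F$, $\Gcal$, and the play, independently of the Turing machine. Fix also a vertex $c_*\in V_a$.

\begin{proposition}\label{prop:select}
From a Turing machine one can compute a positive $z\in\F$ that is the sum of the amounts of a set of {\bf selected} firings of $c_*$, all in gates or waits. If the machine halts, this set is finite. Otherwise it contains a gate firing in every cycle $t\geq t_0$.
\end{proposition}

\begin{proof}
We measure amounts in units of $v_{c_*}D\mu$, and select nothing before cycle $t_0$. In cycle $t\geq t_0$, consider each pair $(q,w)$ and its gates $j,j+1$.

If $q\neq q_t$ and $w\neq w_t$, select nothing. If exactly one of $q=q_t$ and $w=w_t$ holds, select the two firings with $\alpha=p_j/2$ and one firing of gate $j+1$. By~\eqref{eq:amount1}, their total is
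\[
s_t\theta_{qw}-s_{t+1}(\theta_{qw}-2\omega_j-\omega_{j+1})=s_t\theta_{qw}.
\]
If both hold, select the firing with $\alpha=2p_j$ and both firings of gate $j+1$. Their total is
\[
2s_t\theta_{qw}-s_{t+1}(2\theta_{qw}-\omega_j-2\omega_{j+1})=2s_t\theta_{qw}-s_{t+1}\chi_{qw}.
\]
Altogether the gates contribute
\[
s_t\big(\code{q_t}+\code{w_t}\big)-s_{t+1}\big(\code{q_{t+1}}+\gamma\code{w_{2t+2}}+\gamma^2\code{w_{2t+1}}\big),
\]
and this remains true when $q_t=0$ or $w_t=0$.

The sum $\sum_{i=1}^{t-1}\gamma^i\code{w_{2t+1-i}}$ consists of distinct even powers of $u$ in $(\gamma^t,\gamma]$. Select the corresponding firings of the wait. By~\eqref{eq:amount2}, they contribute
\[
s_t\sum_{i=1}^{t-1}\gamma^i\code{w_{2t+1-i}}-s_{t+1}\sum_{i=3}^{t+1}\gamma^i\code{w_{2t+3-i}} .
\]
Now set
\[
z_t:=s_t\Big(\code{q_t}+\code{w_t}+\sum_{i=1}^{t}\gamma^i\code{w_{2t+1-i}}\Big).
\]
The term $i=t$ of $z_t$ equals the term $s_{t+1}\code{w_{t+1}}$ of $z_{t+1}$. Hence the total selected in cycle $t$ is exactly $z_t-z_{t+1}$. Since $z_t\to0$, the selected amounts sum to $z:=v_{c_*}D\mu\,z_{t_0}$. This number depends only on the initial state and queue.
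\end{proof}

\section{Interval Exchange Transformations}\label{sec:iet}

The goal of this section is Proposition~\ref{prop:iet}. We first interpret firings as first return maps, in a form close to the inductions of~\cite{FZ,DU}.

Take a bipartite multigraph with sides $0$ and $1$, nonnegative values $x$, and a cyclic order of the edges at each vertex. An edge $e$ from $c$ on side $0$ to $d$ on side $1$ receives the interval $\{e\}\times[-x_d,x_c)$. It consists of the two {\bf pieces}
\[
I(d,e):=\{e\}\times[-x_d,0),\qquad I(c,e):=\{e\}\times[0,x_c).
\]
Let $T_x$ translate $I(c,e)$ to the left end of the interval of the next edge at $c$, and $I(d,e)$ to the right end of the interval of the next edge at $d$. Placing the intervals side by side makes $T_x$ an interval exchange. For a first return map, the {\bf floors} over a piece are the piece and its images before it returns.

\begin{lemma}\label{lem:induce}
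(i) If a firing changes $x$ to $x'\geq0$, then $T_{x'}$ is the first return map of $T_x$ to the smaller domain, and the floors partition the domain of $T_x$.

(ii) Suppose that a play starts at $x$ and that $S$ is a measurable $T_x$-invariant set. At every stage, $m_c:=|S\cap I(c,e)|$ is independent of $e$, and the vector $(m_c)$ changes by the same firings as $x$.
\end{lemma}

\begin{proof}
(i) Let $c$ fire with amount $h$. We take $c$ on side $0$; the other case is symmetric. The only new pieces whose images leave the new domain are the pieces $I(d,e)$ for which the next edge $e'$ at $d$ ends at $c$. A point $(e,y)$ of such a piece moves to $(e',y+x_c)$. It then passes through the edges at $c$ in order, and its coordinate drops at each step by the value of the other endpoint of the edge entered. Before the circuit is complete, the coordinate is at least $y+x_c-(h-x_d)\geq x_c'$, so the point is outside the new domain. It then arrives at $(e',y+x_c')=T_{x'}(e,y)$. The intermediate floors are disjoint and have total length $h$ in each old piece at $c$, so they fill the removed set.

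(ii) By the proof of (i), firing $c$ removes from every piece at $c$ one floor over each of the same pieces $I(d,e)$. It therefore lowers $|S\cap I(c,e'')|$ by a quantity independent of $e''$. The differences between these measures are constant during the play and tend to $0$, so they vanish. The quantity removed is then $\sum_d\Omega_{cd}m_d$.
\end{proof}

\paragraph{Two covers of $\Gcal$.}
Let $T$ be the interval exchange of the bipartite double cover of $\Gcal$, with the initial values lifted. Let $e_*$ be an edge at the lift of $c_*$ on side $0$.

For $z$ as in Proposition~\ref{prop:select}, replace $c_*$ by two vertices $c_1,c_2$, each with a copy of all edges at $c_*$. Give them the values $z$ and $x_{c_*}-z$. Let $c_1$ perform the selected firings and $c_2$ the others. This is again a play, because the initial value of a vertex in a play is the sum of all its amounts. Choose a vertex $f_*$ in the block of a layer fuse that is linked to $a$ and fires before the first firing of $a$ in $\Wcal$. Let $e_0$ be one of the parallel edges joining $c_1$ and $f_*$.

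Form the fourfold cover with vertices $(i,\iota,s)$, where $\iota\in\Z/2$ is the {\em side} and $s\in\Z/2$ is the {\em sheet}. Every edge changes the side, and only the lifts of $e_0$ change the sheet. Let $T^z$ be the interval exchange of this cover. Only its lengths depend on $z$. In both covers, the play lifts by firing all lifts of a vertex.

\begin{proposition}\label{prop:iet}
(i) The forward $T$-orbit of $(e_*,z)$ contains $(e_*,0)$ if and only if the machine halts.
(ii) If the machine halts, then $T^z$ splits.
(iii) Otherwise $T^z$ is ergodic.
\end{proposition}

\begin{proof}
(i) At each stage of the play, let $y$ be the sum of the selected amounts still to come. Then $0\leq y<x_{c_*}$. If the next firing is selected and has amount $h$, the current map $T_x$ carries $(e_*,y)$ once around the edges at this vertex to $(e_*,y-h)$, with all coordinates at least $y-h$. If the machine halts, the orbit thus reaches $(e_*,0)$. Otherwise these infinitely many segments exhaust the forward orbit, and each meets its current domain only at positive coordinates. Since $(e_*,0)$ lies in every domain, it is never reached.

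(ii) At some stage the lifts of $c_1$ have value $0$. Label each nonempty piece $I(c,e)$ by the sheet of $c$. Two nonempty pieces in one interval now have the same label, so the current map preserves labels. Both labels occur. The floors over the pieces with one label form a nonempty proper invariant finite union of intervals.

(iii) All values stay positive. Let $S$ be invariant, and put $r_c:=m_c/x_c\in[0,1]$, as in Lemma~\ref{lem:induce}. Values at an earlier and a later moment satisfy $x_c=\sum_dN_{cd}x_d'$ with nonnegative integers $N_{cd}$. We have $N_{cd}\geq1$ if a {\em walk} leads from $c$ to $d$, where a walk may always stay in place and may cross an edge when its current vertex fires. Call $N_{cd}x_d'/x_c$ the {\em share} of $d$ in $c$. By Lemma~\ref{lem:induce}(ii), $r_c$ is the average of the later numbers $r_d'$, weighted by these shares.

Let $t^-$ be the moment two rounds before $\Wcal$ in cycle $t$, and let $t^+$ be the moment one round after it. Let $\mathcal H$ be the set of lifts of vertices in $V_{a_1}\cup V_{a_1'}$. There is a constant $C$ such that, for large $t$, all values at $t^-$ are at most $Cs_t$ and all values in $\mathcal H$ at $t^+$ are at least $s_t/C$. A walk from $t^-$ to $t^+$ that ends in $\mathcal H$ therefore gives a share of at least $C^{-2}$. We make three observations, using Proposition~\ref{prop:scheme} and naming each block after its vertex in the scheme.

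(a) {\em From every vertex at $t^-$, a walk reaches $\mathcal H$ by $t^+$.} A fuse moves there when it fires. A vertex of the main module moves to a layer fuse that fires later; this includes $c_1$, since a gate firing is selected. A vertex of any other module moves to $\sL$ during the rounds before $\Wcal$.

(b) {\em The total share of $\mathcal H$ at $(t+1)^-$ in any vertex of $\mathcal H$ at $t^+$ is bounded below.} In the scheme, let $x$ and $x'$ be the value vectors of $(a_1,a_1')$ at $t^+$ and $(t+1)^-$. The difference $o\geq0$ between the effective vector and the value vector is constant during the wait. Thus $x+o=M(x'+o)$, where the nonnegative matrix $M$ undoes the rounds of the isolated module. Since $o=O(s_{t+1})$ and $x'\geq s_{t+1}/C$, we get $x\leq C'Mx'$ for a constant $C'$. The vector $Mx'$ is the contribution of the module itself, and by~\eqref{eq:blocks} the same proportion holds in the cover.

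(c) {\em From every vertex of $\mathcal H$ at $t^-$, a walk reaches any prescribed lift of a vertex in $V_{a_1}$ by $t^+$.} During the two rounds before $\Wcal$, move through $a_1$ to a lift of $f_*$. When it first fires, move to a lift of $c_1$, along $e_0$ or a parallel edge, so as to enter the desired sheet. Staying in that sheet, move to a layer fuse when $c_1$ fires, and from there to $\sL$. Finally move to $a_1$, either directly or through $a_1'$ using the round after $\Wcal$. The two routes end on opposite sides, so one of them reaches the prescribed vertex.

Apply (a) in cycle $t$, then (b), and then (c) in cycle $t+1$. There is $\eta>0$ such that, for all large $t$, one fixed vertex at $(t+1)^+$ has share at least $\eta$ in every vertex at $t^-$. Hence $\max r-\min r$ at $t^-$ is at most $1-\eta$ times its value at $(t+2)^-$. As it never exceeds $1$, it is zero.

So at arbitrarily late stages, $S$ has the same density in every floor. The floors partition the domain and their lengths tend to $0$. By the Lebesgue density theorem, $S$ is null or conull.
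\end{proof}

\section{Three-Slope Minimal Functions}\label{sec:functions}

We now encode an arbitrary interval exchange $T$ with lengths in $\F$ in a minimal function (Proposition~\ref{prop:function}). Fix $b$, $\pi_0$, and $\epsilon$ as in Theorem~\ref{thm:main}; by periodicity we may take $0<b<1$. Fix a rational $h$ with $0<10h<\min(\epsilon,1)$, and put $\pi_{lift}:=(1-6h)\pi_0+3h$. By (C2) and (C3),
\begin{equation}\label{eq:slack}
\pi_{lift}(x)+\pi_{lift}(y)+\pi_{lift}(w)\geq1+3h\qquad\text{whenever }x+y+w\in b+\Z .
\end{equation}
Fix a rational $r>0$ with $3r<\dist(b,\Z)$ and $\pi_{lift}\leq3.1h$ on $[-r,r]$. Put $p:=r/5$.

\subsection{The Additivity Relations}

Let $T$ act on $[0,\ell)$, carrying $[\beta_i,\beta_i+\ell_i)$ to $[\beta_i',\beta_i'+\ell_i)$ for $1\leq i\leq k$. Put $\eta:=3^{-k}p/20$, and rescale $T$ by a rational factor so that $\ell<\eta/2$. With $\ell_0:=\ell$, define for $0\leq i\leq k$
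\[
\alpha_i:=p+3^i\eta,\qquad I_i:=[\alpha_i,\alpha_i+\ell_i]\subseteq(p,1.1p).
\]
The sums $I_i+I_j$ are disjoint for distinct unordered pairs $\{i,j\}$. For $1\leq i\leq k$, define the {\bf peaks}
\[
z_i:=\alpha_0+\alpha_i+\beta_i+\ell_i,\qquad z_i':=\alpha_0+\alpha_i+\beta_i'+\ell_i .
\]
The reflections $y\mapsto z_i-y$ and $y\mapsto z_i'-y$ carry $I_i$ onto the copies in $I_0$ of the $i$-th interval of $T$ and of its image.

Choose nondegenerate closed rational intervals $K_0<\dots<K_s$ in $(2p,2.2p)$ that avoid the peaks and alternate with the distinct peaks, beginning with $K_0$ and ending with $K_s$. Take their centers free of three-term progressions, and take them so short that $K_i+K_j$ meets $2K_l$ only if $i=j=l$. Define the disjoint sets
\[
\Vcal:=\{0.7p\}\cup\bigcup_iI_i\cup\bigcup_jK_j,\qquad
\Pcal:=\{1.4p\}\cup\{z_i,z_i'\mid 1\leq i\leq k\}\cup\bigcup_j2K_j .
\]
Up to order, the pairs $x,y\in\Vcal$ with $x+y\in\Pcal$ are exactly the following: $x=y=0.7p$; the pairs with $y\in I_i$, $i\geq1$, and $x+y\in\{z_i,z_i'\}$; and the pairs with $x$ and $y$ in the same $K_j$.

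Let $\Fcal$ be the space of Lipschitz functions $f:[0,r]\to\R$ that vanish at $0$, are locally constant outside $\Vcal\cup\Pcal$, and satisfy $f(x)+f(y)=f(x+y)$ for all these pairs.

\begin{lemma}\label{lem:space}
If $T$ is ergodic, then $\Fcal=\{0\}$. If $T$ splits, then $\Fcal$ contains a nonzero piecewise linear function with $f(r)=0$.
\end{lemma}

\begin{proof}
Let $T$ be ergodic and $f\in\Fcal$. For almost every $y\in I_i$, $i\geq1$, we have $f'(z_i-y)=f'(y)=f'(z_i'-y)$. So $f'(\alpha_0+\cdot)$ is $T$-invariant, and $f'$ equals one constant $c$ on all the $I_i$. Then $2c\ell=f(1.4p)=2f(0.7p)=0$. Hence $f$ vanishes on $[0,2p]$ and at all peaks. Differentiating the relation on $K_j\times K_j$ shows that $f$ is affine on $K_j$ and $2K_j$, with a common slope $c_j$. The values at the peaks give $c_0=\dots=c_{s-1}=0$. Finally, $c_s|K_s|=f(2\min K_0)=2f(\min K_0)=0$. Thus $f=0$.

If $T$ splits, it has a nonzero invariant step function of integral $0$. Take it as $f'(\alpha_0+\cdot)$, and put $f'(y):=f'(z_i-y)$ on $I_i$ for $i\geq1$. This defines $f$ on $[0,2p]$, with $f=0$ outside $(p,1.1p)$. For $z\in\{z_i,z_i'\}$, the sum $f(y)+f(z-y)$ is constant on $I_i$. Choose slopes on the $K_j$ so that $f(z)$ equals this constant at each peak and $f(2.2p)=0$. Put $f(2x):=2f(x)$ for $x\in[2p,2.2p]$, and $f:=0$ on the rest of $[0,r]$.
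\end{proof}

\subsection{The Minimal Function}

The function $\pi_{lift}$ equals $1/2$ at both ends of $[b/2,(b+1)/2]$. Fix a rational piecewise linear approximation on this interval, with the same end values and error at most $h/20$. For a sufficiently large integer $L$, replace its pieces by fine rational zigzags with slopes $\pm L$, and extend by (C2) and periodicity. We obtain a continuous periodic function $\pi_{zig}$ that satisfies (C2), with $\|\pi_{zig}-\pi_{lift}\|_\infty\leq h/10$.

Let $S_0:=\Z$, $S_1:=\Vcal+\Z$, and $S_2:=b-\Pcal+\Z$. Their union $S$ is disjoint from $b-S$. Define
\begin{align*}
W(x)&:=\min\big\{L\dist(x,S_0),\ 2h+L\dist(x,S_1),\ 1-4h+L\dist(x,S_2)\big\},\\
\pi(x)&:=\max\big\{1-W(b-x),\ \min\{\pi_{zig}(x),W(x)\}\big\}.
\end{align*}
We take $L$ so large that $2/L$ is less than $p/2$ and less than the distance between any two of the six sets $S_i$ and $b-S_i$.

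\begin{proposition}\label{prop:function}
The function $\pi$ is continuous, piecewise linear, and minimal. Its slopes are $0$ and $\pm L$, its data lie in $\F$, and $\|\pi-\pi_0\|_\infty<\epsilon$. It is extreme if $T$ is ergodic, and it is not extreme if $T$ splits.
\end{proposition}

\begin{proof}
We have $W<1$ only within distance $1/L$ of $S$. So for each $x$, one of $W(x)$ and $W(b-x)$ is at least $1$. If $W(b-x)\geq1$, then
\[
\pi(x)=\min\{\pi_{zig}(x),W(x)\},\qquad \pi(b-x)=1-\pi(x).
\]
This gives (C1) and (C2). Since $2.9h\leq\pi_{zig}\leq3.2h$ on $[-r,r]$, we have $\pi=2h$ on $\Vcal$, $\pi=4h$ on $\Pcal$, and $\|\pi-\pi_{zig}\|_\infty\leq3.2h$. Hence $\|\pi-\pi_0\|_\infty\leq6.3h<\epsilon$. The slope of $\pi$ is $0$ on the intervals of $\Vcal\cup\Pcal$, on their images under $x\mapsto b-x$, and on the integer translates of these. We call these intervals {\em flat}. Elsewhere the slope is $\pm L$. All operations in the construction preserve $\F$.

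{\bf Subadditivity.} By (C2), we must show that $\pi(x)+\pi(y)+\pi(w)\geq1$ whenever $x+y+w\in b+\Z$. Call a point {\em low} if it is within $1/L$ of $S_1\cup S_2$ and $\pi=W$ there. A point with $\pi<\pi_{zig}$ is either low or satisfies $\pi(x)=L\dist(x,\Z)$.

{\bf Case 1:} One of the points, say $x$, has $\pi(x)=L\dist(x,\Z)$. Then $\pi(x)+\pi(y)\geq\pi(x+y)$, because $\pi$ is periodic and $L$-Lipschitz.

{\bf Case 2:} Case 1 does not apply, and at most two points are low. We have $\pi\geq\pi_{lift}-1.1h$ at a low point and $\pi\geq\pi_{lift}-0.1h$ at the others. By~\eqref{eq:slack}, the sum is at least $1+0.7h$.

{\bf Case 3:} All three points are low. They cannot all be near $S_1$, as $3r<\dist(b,\Z)$. If at least two are near $S_2$, the sum is at least $2-8h>1$. If only $w$ is near $S_2$, the sum is
\[
1+L\big(\dist(x,S_1)+\dist(y,S_1)+\dist(w,S_2)\big).
\]

Thus $\pi$ is minimal. Outside Case 1, equality holds exactly when $x,y\in\Vcal$ and $x+y\in\Pcal$, up to permutations and integer translations.

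{\bf Extremality.} Let $T$ be ergodic, and let $\pi=(\pi_1+\pi_2)/2$ with $\pi_1,\pi_2$ minimal. Then $\pi_1$ is additive on every pair on which $\pi$ is additive. It is also Lipschitz, because it is subadditive and $0\leq\pi_1(x)\leq2L|x|$. Near $0$ we have $\pi(x)=L|x|$. Additivity therefore makes $\pi_1$ linear on each side of $0$, say with slope $cL+\beta$ on the right and $-cL+\beta$ on the left.

Inside an interval where $\pi$ has slope $\pm L$, we have $\pi(y\pm x)=\pi(y)+\pi(\pm x)$ for small $x>0$. So $\pi_1$ has slope $\pm cL+\beta$ there. Consequently
\[
f(x):=\pi_1(x)-c\pi(x)-\beta x
\]
is locally constant outside the flat intervals, and its restriction to $[0,r]$ belongs to $\Fcal$. By Lemma~\ref{lem:space}, $f=0$ on $[0,r]$. Both $f(x)+f(b-x)$ and $f(x+1)-f(x)$ are constant, so $f$ is constant on every flat interval. Hence $f=0$ everywhere. Periodicity gives $\beta=0$, and evaluation at $b$ gives $c=1$. Thus $\pi_1=\pi$.

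{\bf Non-extremality.} Let $T$ split, and take $f$ from Lemma~\ref{lem:space}. Define a continuous periodic function $\phi$ that equals $f(x)$ on $[0,r]$, equals $-f(b-x)$ on $[b-r,b]$, and is zero on the rest of $[0,1]$. Then $\phi(x)+\phi(b-x)=0$, and $\phi$ is locally constant outside the flat intervals.

The sum of $\phi$ vanishes on every triple on which the sum of $\pi$ is $1$. In Case 3, this is the definition of $\Fcal$. In Case 1, translate $x$ so that $|x|=\dist(x,\Z)$. Equality means that $\pi(x)=\pi(x+y)-\pi(y)=L|x|$. The segments from $0$ to $x$ and from $y$ to $x+y$ then contain no flat subinterval, so $\phi(x)=0$ and $\phi(x+y)=\phi(y)$.

The functions $\pi(x)+\pi(y)-\pi(x+y)$ and $\phi(x)+\phi(y)-\phi(x+y)$ are affine on the cells of a common finite subdivision of $[0,1]^2$. At each vertex, either the first is positive or both vanish. So $\pi\pm t\phi$ are subadditive for small $t>0$, and they are nonnegative because they are also bounded. They vanish on $\Z$ and satisfy (C2). They are therefore distinct minimal functions with average $\pi$.
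\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:iet}}\label{sec:proof}

Fix the universal automaton of Section~\ref{sec:automaton}. Proposition~\ref{prop:scheme} and Lemma~\ref{lem:graph} then provide the field $\F$, the multigraph $\Gcal$, and its initial values. These finite data are chosen once.

Given a Turing machine, compute $z$ by Proposition~\ref{prop:select}. Proposition~\ref{prop:iet}(i) reduces halting to the orbit problem for the fixed map $T$ and the fixed target $(e_*,0)$. This proves Theorem~\ref{thm:iet}(i). The map $T^z$ has a fixed permutation, and its lengths are positive elements of $\F$ computable from $z$. Parts (ii) and (iii) of Proposition~\ref{prop:iet} prove Theorem~\ref{thm:iet}(ii).

For Theorem~\ref{thm:main}, fix also $h$, $r$, and the rational approximation of $\pi_{lift}$ from Section~\ref{sec:functions}. They depend only on $b$, $\pi_0$, and $\epsilon$. The rest of that construction uses only arithmetic and comparisons in $\F$, so we can carry it out for $T^z$. By Proposition~\ref{prop:function}, the resulting function $\pi$ satisfies (i) and (ii). If the machine halts, then $T^z$ splits and $\pi$ is not extreme. If it does not halt, then $T^z$ is ergodic and $\pi$ is extreme. \qed

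\end{document}
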